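\documentclass[12pt]{article}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gaW}{\gamma_\A^\mathrm{W}}
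\newcommand{\gaM}{\gamma_\A^\mathrm{M}}
\newcommand{\gaK}[1]{\gamma_\A^{\mathrm{K},{#1}}}
\newcommand{\la}{\ell_\A}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\ord}{ord}

\title{On the linear independence of finite analogues of Euler's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kaneko, Matsusaka and Seki defined a sequence of finite analogues of Euler's constant and showed that they agree up to rational linear combinations of $1$ and finite logarithms.
Consequently the first $M$ of them span a $\Q$-vector space of dimension at most $\pi(M)+O(1)$.
We prove unconditionally that this dimension is asymptotic to $\pi(M)$, and that almost all of the analogues are irrational.
It also follows from the proof that all but $O(\log N\log\log N)$ prime bases up to $N$ have infinitely many non-Wieferich primes.
\end{abstract}

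\section{Introduction}

Whether Euler's constant
\[ \gamma=\lim_{n\to\infty}(H_n-\log n),\qquad H_n=1+\frac12+\cdots+\frac1n, \]
is rational is an old open question. This article deals with questions of the same kind in the $\Q$-algebra
\[ \A\coloneqq\Biggl(\prod_p\Z/p\Z\Biggr)\Bigg/\Biggl(\bigoplus_p\Z/p\Z\Biggr), \]
the home of the finite multiple zeta values of Kaneko and Zagier~\cite{KZ}. An element of $\A$ is called \emph{irrational} if it lies outside the diagonal copy of $\Q$. The letters $p$ and $l$ are reserved for primes, and subspaces of $\A$ and their dimensions are taken over $\Q$.

The part of the logarithm is played in $\A$ by the Fermat quotient $q_p(x)=(x^{p-1}-1)/p$. For $x\in\Q^\times$ one puts
\[ \log_\A(x)\coloneqq(q_p(x)\bmod p)_p,\qquad \la(x)\coloneqq x\log_\A(x), \]
and $\log_\A\colon\Q^\times\to\A$ is a homomorphism. Kaneko, Matsusaka and Seki~\cite{KMS} proposed elements $\gaW,\gaM,\gaK{1},\gaK{2},\dots$ of $\A$ as counterparts of $\gamma$. Their main theorems express the differences of these elements through $1$ and values of $\log_\A$. Matsusaka, Miyazaki and Yara~\cite{MMY} extended the formulas by a rational parameter.

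Such formulas bound the span of the analogues from above. They leave open whether the analogues are really different, because it is hard to show that a value of $\log_\A$ is non-zero. Indeed, $\log_\A(x)\neq0$ says that there are infinitely many non-Wieferich primes to base $x$. Silverman~\cite{Sil} derived this for $x\neq\pm1$ from the ABC-conjecture, and Matsusaka and Seki~\cite[Theorem~8.1]{MS} showed unconditionally that $\log_\A(x)\notin\Q^\times$. Very recently Bachmann~\cite{Bac}, using a determinant method of Matsusaka~\cite{Mat}, proved $\log_\A(2)\neq0$, and Ogarko~\cite{Oga} showed that more than a third of its components are non-zero. Hence the analogues span a space of dimension at least two. To our knowledge, it was not known that this space is infinite-dimensional.

Our purpose is to prove, without any hypothesis, that the upper bound coming from~\cite{KMS} is asymptotically exact:
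\[ \dim\bigl\langle\gaW,\gaM,\gaK{1},\dots,\gaK{M}\bigr\rangle\sim\pi(M)\qquad(M\to\infty), \]
where $\pi(M)$ is the number of primes up to $M$. We deduce that $\gaK{m}$ is irrational for almost all $m$. The precise statements are in Section~\ref{sec:span}. They rest on a theorem counting rational points, somewhat in the spirit of Bombieri and Pila~\cite{BP}, which is stated in Section~\ref{sec:entropy} and proved in Sections~\ref{sec:aux} and~\ref{sec:zero}. The irrationality results are proved in Section~\ref{sec:more}.

\section{The span of the analogues, Wilson, Mascheroni and Kluyver}\label{sec:span}

Write $x/\log(1+x)=\sum_{n\ge0}G_nx^n$ for the generating series of the Gregory coefficients. The analogues introduced in~\cite{KMS} are
\[ \gaW\coloneqq\left(\frac{(p-1)!+1}{p}\bmod p\right)_p,\qquad
\gaM\coloneqq\left(\sum_{n=1}^{p-2}\frac{|G_n|}{n}\bmod p\right)_p \]
and, for $m\ge1$,
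\[ \gaK{m}\coloneqq\left(m!\sum_{n=1}^{p-m-1}\frac{|G_n|}{n(n+1)\cdots(n+m)}\bmod p\right)_p+H_m-\la(m+1). \]
They are related as follows.

\begin{proposition}[{Kaneko--Matsusaka--Seki~\cite[Theorems~2.4 and~4.2]{KMS}}]\label{prop:KMS}
One has $\gaM=\gaW+\la(2)-1$ and, for $m\ge1$,
\[ \gaK{m}=\gaW-1+(H_m-1)\la(m+1)+\sum_{j=1}^{m-1}(-1)^{m-j}\binom mj\frac{\la(j+1)}{m-j}. \]
\end{proposition}

\begin{definition}
Let $\cE_M\subset\A$ be the span of $\gaW,\gaM,\gaK{1},\dots,\gaK{M}$, and let $\cL_y\subset\A$ be the span of the $\log_\A(l)$ with $l\le y$.
\end{definition}

The space $\cL_y$ contains $\log_\A(j)$ for every positive integer $j\le y$, so Proposition~\ref{prop:KMS} gives $\dim\cE_M\le\pi(M+1)+2$. Our main theorem supplies the matching lower bound.

\begin{theorem}\label{thm:main}
For $M\ge3$ we have $\cE_M=\Q+\Q\gaW+\cL_{M+1}$, and both $\dim\cE_M$ and $\dim\cL_M$ are of the form
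\[ \pi(M)+O\!\left(\frac{M\log\log M}{(\log M)^2}\right). \]
\end{theorem}

In other words, modulo the linear relations that follow from Proposition~\ref{prop:KMS} and the functional equation of $\log_\A$, these $M+2$ analogues satisfy only $o(\pi(M))$ independent relations. For the individual constants we obtain the following.

\begin{theorem}\label{thm:almostall}
Let $V\subset\A$ be a subspace of dimension at most $d$. For $M\ge3$,
\[ \#\{m\le M:\gaK{m}\in V\}\ll_d\frac{M\log\log M}{\log M}. \]
In particular, $\gaK{m}$ is irrational for all $m$ outside a set of density zero.
\end{theorem}

The implied constant depends on $d$ alone. Hence, for each fixed $t$, the elements $1,\gaK{m_1},\dots,\gaK{m_t}$ are linearly independent for all but $o(M^t)$ tuples with $m_1,\dots,m_t\le M$.

\section{Counting by entropy, Kontsevich}\label{sec:entropy}

The residue $q_p(x)\bmod p$ depends on $x$ modulo $p^2$. If $P_0+\cdots+P_s=1$, however, the combination $\sum_iP_iq_p(P_i)$ is a value of the polynomial
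\begin{equation}\label{eq:witt}
w_p(x)\coloneqq\frac{x_0^p+x_1^p+\cdots+x_s^p-1}{p}\in\Z[x_1,\dots,x_s],\qquad x_0\coloneqq1-x_1-\cdots-x_s,
\end{equation}
which has degree at most $p$. Up to sign, this is the entropy modulo $p$ of Kontsevich~\cite{Kon}, studied further by Leinster~\cite{Lei}.

\begin{definition}
For $s\ge1$, let $\Sigma_s$ be the set of tuples $P=(P_0,\dots,P_s)$ of positive rational numbers with sum $1$. We write $\den(P)$ for the least common denominator of the $P_i$ and put
\[ S_\A(P)\coloneqq\sum_{i=0}^s\la(P_i)\in\A. \]
\end{definition}

The next theorem says that $S_\A$ rarely takes its values in a given subspace. Its uniformity in $s$ and $d$ will be essential.

\begin{theorem}\label{thm:count}
Put $C=5\cdot10^5$. Let $s\ge1$ and $d\ge0$ be integers, $r=s+d$, and $h\ge s$ a real number. If $V\subset\A$ is a subspace of dimension at most $d$, then
\[ \#\{P\in\Sigma_s:\den(P)\le e^h,\ S_\A(P)\in V\}\le\left(r^2\Bigl(\frac{Ch}{s}\Bigr)^{s}\right)^{r+2}. \]
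\end{theorem}

We postpone the proof and first deduce Theorem~\ref{thm:main}. The required points of $\Sigma_s$ come from the pigeonhole principle, as in the construction of unit equations with many solutions by Erd\H{o}s, Stewart and Tijdeman~\cite{EST}.

\begin{corollary}\label{cor:integers}
Let $A$ be a non-empty set of positive integers not exceeding $e^h$, and suppose that $\log_\A(A)$ lies in a subspace $V$ of dimension at most $d$. Then, for every integer $s$ with $1\le s\le h$,
\[ \log\#A\le\frac{2h}{s}+(s+d+3)\left(\log\frac{2Ch}{s}+\frac{2\log(s+d+1)}{s}\right). \]
\end{corollary}

\begin{proof}
A tuple $(c_0,\dots,c_s)\in A^{s+1}$ has sum at most $(s+1)e^h\le e^{2h}$. So some integer $b\le e^{2h}$ is the sum of at least $(\#A)^se^{-2h}$ such tuples. They give distinct points $P=(c_0/b,\dots,c_s/b)\in\Sigma_s$ with
\[ S_\A(P)=\sum_{i=0}^sP_i\log_\A(c_i)-\log_\A(b)\in V+\Q\log_\A(b). \]
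Apply Theorem~\ref{thm:count} with $(2h,d+1)$ in place of $(h,d)$, take logarithms and divide by~$s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:KMS} shows that $\cE_M\subset\Q+\Q\gaW+\cL_{M+1}$. It also gives $1=\gaW-\gaK{1}$ and $2\log_\A(2)=\gaM-\gaK{1}$. Since $H_m\ne1$ for $m\ge2$, induction on $m$ yields $\log_\A(m+1)\in\cE_m$, and the first assertion follows.

It remains to bound $d=\dim\cL_y$ from below for large $y$. Put $t=\pi(y)$, so that $d\le t$, and
\[ s=\left\lfloor\frac{t}{\log y}\right\rfloor,\qquad J=\left\lfloor\frac{t}{(\log y)^2}\right\rfloor,\qquad h=2st. \]
Let $A$ consist of the $J^t$ integers $\prod_{l\le y}l^{j_l}$ with $0\le j_l<J$. Their real logarithms are at most $Jt\log y\le h$, and $\log_\A(A)\subset\cL_y$. As $s+d+3=O(t)$, Corollary~\ref{cor:integers} gives
\[ t(\log t-2\log\log y)\le(s+d+3)\log t+O(t). \]
Therefore
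\[ t-d\ll s+\frac{t\log\log y}{\log t}\ll\frac{y\log\log y}{(\log y)^2}.\qedhere \]
\end{proof}

\section{An auxiliary polynomial, Stepanov}\label{sec:aux}

For a single prime $p$, Mit'kin~\cite{Mit} and Heath-Brown~\cite{HB} bounded the number of times the truncated logarithm takes a given value. They used Stepanov's method, with an auxiliary polynomial in $x$, $x^p$ and the truncated logarithm. We construct a polynomial of this shape over $\Q$, using many primes at once. As in~\cite{Mat,Bac}, the primes enter through a rational matrix whose reductions have small rank.

Fix $s,d,r,h,V$ as in Theorem~\ref{thm:count}, and let $\cP_0$ be the finite set to be counted. Choose $\lambda_1,\dots,\lambda_d$ spanning $V$. For each $P\in\cP_0$ choose rational numbers $a_j(P)$ with $S_\A(P)=\sum_ja_j(P)\lambda_j$, and put
\[ \theta(P)\coloneqq(P_1,\dots,P_s,a_1(P),\dots,a_d(P))\in\Q^r. \]
For $\cP\subset\cP_0$, let $\cF_j(\cP)$ be the space of functions $\cP\to\Q$ of the form $P\mapsto f(\theta(P))$, where $f\in\Q[\theta_1,\dots,\theta_r]$ has degree at most $j$. We need a weak form of Macaulay's bound for Hilbert functions.

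\begin{lemma}\label{lem:hilbert}
For $j\ge0$ we have $(j+1)\dim\cF_{j+1}(\cP)\le(j+r+1)\dim\cF_j(\cP)$.
\end{lemma}

\begin{proof}
Use the graded lexicographic order, and call a monomial standard if, as a function on $\cP$, it is not a linear combination of smaller monomials. The standard monomials of degree at most $j$ form a basis of $\cF_j(\cP)$, and divisors of standard monomials are standard. Let $B_j$ be the set of $(\delta_0,\dots,\delta_r)\in\Z_{\ge0}^{r+1}$ with sum $j$ for which $\theta_1^{\delta_1}\cdots\theta_r^{\delta_r}$ is standard. Lowering a positive entry by $1$ takes an element of $B_{j+1}$ to one of $B_j$. Hence
\[ (j+1)\#B_{j+1}=\sum_{i=0}^r\sum_{\delta\in B_{j+1}}\delta_i\le\sum_{i=0}^r\sum_{\delta\in B_j}(\delta_i+1)=(j+r+1)\#B_j.\qedhere \]
\end{proof}

We fix the parameters
\[ g\coloneqq\frac{300h}{s},\qquad k\coloneqq\lceil11(2eg)^s\rceil,\qquad\mu\coloneqq2rk. \]
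Then, using Lemma~\ref{lem:hilbert} and $(1+r/\mu)^{2k}\le e$ for the second inequality,
\begin{equation}\label{eq:param}
k\le\Bigl(\frac{19800h}{s}\Bigr)^s,\qquad\dim\cF_{\mu+2k}(\cP)\le e\dim\cF_\mu(\cP).
\end{equation}

Write $x=(x_1,\dots,x_s)$ and define $x_0$ as in~\eqref{eq:witt}. We regard $P\in\Sigma_s$ as the point $x=(P_1,\dots,P_s)$, and near it we consider the holomorphic function
\[ X_P(x)\coloneqq\sum_{i=0}^sP_i\log\frac{x_i}{P_i},\qquad X_P(P)=0. \]
Let $\cM_n\subset\Q[x,X]$ be the span of the monomials $x^\alpha X^j$ with $|\alpha|\le n$ and $0\le j<k$. An element $\Delta$ of $\cF_\mu(\cP)\otimes\cM_n$ is a family of polynomials
\[ \Delta_P(x,X)=\Delta(x,\theta(P),X)\in\cM_n\qquad(P\in\cP), \]
obtained by specializing one polynomial $\Delta(x,\theta,X)$ of degree at most $\mu$ in $\theta$.

\begin{proposition}\label{prop:aux}
Let $\cP\subset\cP_0$ be non-empty and let $n$ be sufficiently large. Let $\mathcal K$ be the space of those $\Delta\in\cF_\mu(\cP)\otimes\cM_n$ for which $\Delta_P(x,X_P(x))$ vanishes to order at least $4n$ at $P$, for every $P\in\cP$. Then
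\[ \dim\mathcal K>\frac12\dim\bigl(\cF_\mu(\cP)\otimes\cM_n\bigr). \]
\end{proposition}

\begin{proof}
In this proof $n\to\infty$ and everything else is fixed. We use the prime number theorem in the forms $\pi(z)\sim z/\log z$ and $\sum_{p\le z}(\log p)/p=\log z+\mathrm{const}+o(1)$. Choose monomials $f_1,\dots,f_\phi$ in $\theta$ of degree at most $\mu$ giving a basis of $\cF_\mu(\cP)$, and put
\[ R\coloneqq\dim\bigl(\cF_\mu(\cP)\otimes\cM_n\bigr)=\phi k\binom{n+s}{s}\ge\frac{\phi kn^s}{s!}. \]

For $P\in\cP$ write $b=\den(P)$ and $P_i=c_i/b$. We introduce affine coordinates $v=(v_1,\dots,v_s)$ centred at $P$ by
\[ x_i=P_i(1+u_i)\quad(0\le i\le s),\qquad u_0=-\sum_{i=1}^sc_iv_i,\qquad u_i=c_0v_i\quad(1\le i\le s). \]
This is consistent because $\sum_{i=0}^sP_iu_i=0$, and it gives $X_P=\sum_{i=0}^sP_i\log(1+u_i)$. Consider the matrix with rows indexed by the pairs $(P,\tau)$, $|\tau|<4n$, and with $R$ columns indexed by the triples $(i,\alpha,j)$, whose entry is the coefficient of $v^\tau$ in
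\[ b^nf_i(\theta(P))\,x^\alpha X_P^j. \]
Its kernel is $\mathcal K$. Suppose that its rank $R'$ is at least $R/2$, and let $D$ be a non-zero minor of order $R'$. We shall estimate $D$ in two incompatible ways.

\medskip
\emph{Size and denominator.} If all $|v_i|\le1/(2b)$, then $|u_i|\le1/2$, $|x_i|\le2$ and $|X_P|\le1$. By Cauchy's inequality, the entries are $O((2e^h)^{5n})$.

Let $\Lambda$ be the least common multiple of the products $t_1\cdots t_j$ of positive integers with $j<k$ and $t_1+\cdots+t_j<4n$. The $u_i$ and $b^nx^\alpha$ lie in $\Z[v]$, so there is a positive integer $B$, independent of $n$, such that $B\Lambda$ is a common denominator of the entries. We have $\ord_p\Lambda\le k\log(4n)/\log p$, and also $\ord_p\Lambda\le4n/p$ because $\ord_pt\le t/p$. Thus
\[ \log\Lambda\le k\log(4n)\,\pi(4n/k)+4n\sum_{4n/k<p\le4n}\frac{\log p}{p}=4n(1+\log k)+o(n). \]
Since $\log R=o(n)$, the non-zero integer $D^*=(B\Lambda)^{R'}D$ satisfies
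\begin{equation}\label{eq:upper}
\frac{\log|D^*|}{R'n}\le5h+9+4\log k+o(1)\le58h+o(1).
\end{equation}
The last step uses $\log k\le10s+s\log(h/s)\le11h$, which follows from~\eqref{eq:param}.

\medskip
\emph{Divisibility.} Let $p$ be a prime with
\begin{equation}\label{eq:range}
\frac{gn}{se^s}<p\le\frac{gn}{s},
\end{equation}
and put $\rho=\lfloor gn/p\rfloor$, so that $s\le\rho\le se^s$. Represent each $\lambda_j$ by a fixed sequence of integers $(\lambda_{j,p})_p$. The set $\cP$ is finite, so for large $n$ every such $p$ is odd and, for all $P\in\cP$, the $P_i$ are $p$-adic units, the $a_j(P)$ are $p$-integral, and
\begin{equation}\label{eq:hyp}
\sum_{i=0}^sP_iq_p(P_i)\equiv\sum_{j=1}^da_j(P)\lambda_{j,p}\pmod p.
\end{equation}

Let $\cO=\Z_p[\varpi]$ with $\varpi^p=p$, and replace $v$ by $\varpi v$. This multiplies the row $(P,\tau)$ by $\varpi^{|\tau|}$. After the substitution, $(1+u_i)^p=1+p\omega_i$ with $\omega_i\in\cO[v]$ without constant term, and
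\[ \log(1+u_i)=\frac1p\log(1+p\omega_i)\in\omega_i+p\,\cO[[v]]. \]
Consequently $X_P\in\cO[[v]]$, and by~\eqref{eq:hyp}
\[ w_p(x)=\sum_{i=0}^sP_iq_p(P_i)+\sum_{i=0}^sP_i^p\omega_i\equiv\sum_{j=1}^da_j(P)\lambda_{j,p}+X_P\pmod{p\,\cO[[v]]}. \]
Moreover $x_i^p\equiv P_i$ to the same modulus. Now let $P$ vary, and view $x_i$, $\theta_i$ and $X=(X_P)_P$ as elements of the product ring $\cO[[v]]^{\cP}$. The congruences say that this ring contains $\xi_0,\dots,\xi_s$ with
\begin{equation}\label{eq:frob}
X=w_p(x)-\sum_{j=1}^d\lambda_{j,p}\theta_{s+j}+p\xi_0,\qquad x_i^p=\theta_i+p\xi_i\quad(1\le i\le s).
\end{equation}

In $f_i(\theta)x^\alpha X^j$, eliminate $X$ by the first relation of~\eqref{eq:frob}, and then reduce the exponents of $x_1,\dots,x_s$ by the others. Since $\deg w_p\le p$ and $n/p\le se^s\le k$, the result is a $\Z$-linear combination of products
\[ x^\beta\,\theta^\delta\,(p\xi_0)^{\varepsilon_0}\cdots(p\xi_s)^{\varepsilon_s},\qquad0\le\beta_1,\dots,\beta_s<p,\quad|\delta|\le\mu+j+\frac np\le\mu+2k. \]
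Those with $|\varepsilon|\ge\rho$ vanish modulo $p^\rho$. By~\eqref{eq:param}, the functions $\theta^\delta$ on $\cP$ generate a free $\Z$-module of rank at most $e\phi$. Modulo $p^\rho$, therefore, all columns lie in an $\cO$-module generated by integral vectors whose number is at most
\[ e\phi\,p^s\binom{\rho+s}{s+1}\le e\phi\,p^s\,\frac{\rho(2\rho)^s}{(s+1)!}\le\frac{e\phi(2eg)^sn^s}{s!}\le\frac R4\le\frac{R'}2. \]

So the rescaled square matrix is the sum of a matrix over $\cO$ of rank at most $R'/2$ and $p^\rho$ times a matrix over $\cO$. By multilinearity its determinant has $\ord_p$ at least $\rho R'/2$. Undoing the rescaling and using $\rho\ge gn/(2p)$, we get
\[ \ord_pD^*\ge\ord_pD\ge R'\Bigl(\frac\rho2-\frac{4n}{p}\Bigr)\ge\frac{R'n}{p}\Bigl(\frac g4-4\Bigr). \]
The sum of $(\log p)/p$ over the range~\eqref{eq:range} is $s+o(1)$. Hence
\begin{equation}\label{eq:lower}
\frac{\log|D^*|}{R'n}\ge\Bigl(\frac g4-4\Bigr)s+o(1)\ge71h+o(1),
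\end{equation}
which contradicts~\eqref{eq:upper} for large $n$.
\end{proof}

\begin{remark}
The heights of the $a_j(P)$ and the exceptional primes in~\eqref{eq:hyp} affect only how large $n$ has to be. The long range~\eqref{eq:range} is what puts $h/s$, rather than $h$, into Theorem~\ref{thm:count}, and this is needed for the leading constant $1$ in Theorem~\ref{thm:main}.
\end{remark}

\section{A zero estimate, Gibbs}\label{sec:zero}

We keep the notation of the previous section, and show that an element of $\mathcal K$ can be non-zero at only a limited number of points $P$. The bound does not depend on $n$.

\begin{proposition}\label{prop:zero}
Let $\nu\ge1$ and $n\ge\binom{\nu+r+1}{r+1}$ be integers. Let $\Delta\in\CC[x,\theta,X]$ have degree at most $n$ in $x$ and total degree at most $\nu$ in $(\theta,X)$. Let $\cS\subset\cP_0$ be such that, for each $P\in\cS$, the polynomial $\Delta_P=\Delta(x,\theta(P),X)$ is non-zero and $\Delta_P(x,X_P(x))$ vanishes to order at least $4n$ at $P$. Then
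\[ \#\cS\le\binom{s+r+1}{s}(s+1)^s\nu^{r+1}. \]
\end{proposition}

Put $\theta_0=1-\theta_1-\cdots-\theta_s$ and consider the commuting derivations
\[ \nabla_i\coloneqq\frac{\partial}{\partial x_i}+\Bigl(\frac{\theta_i}{x_i}-\frac{\theta_0}{x_0}\Bigr)\frac{\partial}{\partial X}\qquad(1\le i\le s). \]
If $\theta$ and $c$ are constant and $\Phi(x)$ is a branch of $c+\sum_{i=0}^s\theta_i\log x_i$, then
\begin{equation}\label{eq:chain}
\partial_x^\tau\bigl(\Delta(x,\theta,\Phi(x))\bigr)=(\nabla^\tau\Delta)(x,\theta,\Phi(x)).
\end{equation}
For $|\tau|\le2n$ we set
\[ \Delta^{(\tau)}\coloneqq(x_0x_1\cdots x_s)^{|\tau|}\nabla^\tau\Delta. \]
By induction on $|\tau|$, this is a polynomial of degree at most $n+s|\tau|\le(2s+1)n$ in $x$ and of total degree at most $\nu$ in $(\theta,X)$. For $P\in\cS$ let $\widehat P\in\CC^{s+r+1}$ be the point $(x,\theta,X)=(P,\theta(P),0)$.

The following lemma rests on Gibbs' inequality, and it is the reason for requiring the $P_i$ to be positive.

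\begin{lemma}\label{lem:curve}
Under the assumptions of Proposition~\ref{prop:zero}, let $Y\subset\CC^{s+r+1}$ be an irreducible algebraic curve on which all $\Delta^{(\tau)}$ with $|\tau|\le2n$ vanish. Then $Y$ contains at most one of the points $\widehat P$, $P\in\cS$.
\end{lemma}

\begin{proof}
Suppose that $\widehat P$ and $\widehat{P'}$ lie on $Y$. Take a non-constant holomorphic map $t\mapsto(x(t),\theta(t),X(t))$ from a small disc to $Y$ which sends $0$ to $\widehat P$. For $x$ near $P$ put
\[ F_t(x)\coloneqq\Delta\Bigl(x,\theta(t),c(t)+\sum_{i=0}^s\theta_i(t)\log\frac{x_i}{P_i}\Bigr),\qquad c(t)\coloneqq X(t)-\sum_{i=0}^s\theta_i(t)\log\frac{x_i(t)}{P_i}. \]
Then $F_0(x)=\Delta_P(x,X_P(x))$, and~\eqref{eq:chain} shows that $(\partial_x^\tau F_t)(x(t))=0$ for $|\tau|\le2n$. Differentiating with respect to $t$, we find by induction on $j$ that
\begin{equation}\label{eq:tderiv}
(\partial_t^j\partial_x^\tau F_t)(x(t))=0\qquad(|\tau|+j\le2n).
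\end{equation}

The function $F_t(x)$ is a polynomial of degree at most $\nu$ in $\theta_1(t),\dots,\theta_r(t),c(t)$, with coefficients depending only on $x$. So we can write
\[ F_t(x)=\sum_{i=1}^{u}\chi_i(t)\Psi_i(x),\qquad u\le\binom{\nu+r+1}{r+1}\le n, \]
with holomorphic $\Psi_i$ and linearly independent holomorphic $\chi_i$. The Wronskian of the $\chi_i$ is not identically zero. Hence~\eqref{eq:tderiv} with $0\le j<u$ gives $(\partial_x^\tau\Psi_i)(x(t))=0$ for $|\tau|\le n$ and all $i$. In particular
\begin{equation}\label{eq:along}
(\partial_x^\tau F_0)(x(t))=0\qquad(|\tau|\le n)
\end{equation}
identically in $t$.

Write $\Delta_P=\sum_{j=0}^JA_j(x)X^j$ with $A_J\ne0$, and choose $\tau$ with $|\tau|\le n$ such that $\partial_x^\tau A_J$ is a non-zero constant. Then $\partial_x^\tau F_0$ is a polynomial of degree $J$ in $X_P$, with coefficients in $\CC[x,(x_0\cdots x_s)^{-1}]$ and with this constant as leading coefficient. By~\eqref{eq:along}, $J\ge1$ and $X_P(x(t))$ is algebraic over $\CC(Y)$, where $\CC(Y)$ is embedded in the field of meromorphic functions of $t$.

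With $b=\den(P)$ we have $bX_P=\log\psi$ for the polynomial $\psi=\prod_{i=0}^s(x_i/P_i)^{bP_i}$. If $\psi$ were non-constant on $Y$, then $\CC(Y)$ would be algebraic over $\CC(\psi)$, and the logarithm would be an algebraic function. Thus $\psi=1$ on $Y$. Evaluating at $\widehat{P'}$, we obtain
\[ \prod_{i=0}^s\Bigl(\frac{P'_i}{P_i}\Bigr)^{P_i}=1=\sum_{i=0}^sP_i\cdot\frac{P'_i}{P_i}. \]
This is the case of equality between the weighted geometric and arithmetic means. All ratios $P'_i/P_i$ therefore coincide, and $P'=P$.
\end{proof}

We pass from curves to a count of points by a positivity argument, of the kind used for Dyson's lemma by Esnault and Viehweg~\cite{EV} and by Nakamaye~\cite{Nak}. Two standard facts are needed.

The first is Kleiman's theorem~\cite[Theorem~1.4.9]{Laz}: a Cartier divisor on an irreducible projective variety which has non-negative degree on every irreducible curve has non-negative top self-intersection number. The second concerns the blow-up of a smooth projective variety $Z$ along an ideal sheaf defining a finite subscheme. If $E$ is the exceptional Cartier divisor, then $-(-E)^{\dim Z}$ is the sum of the Samuel multiplicities of the ideal at the points of that subscheme~\cite[\S4.3]{Ful}.

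\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Compactify the $(x,\theta,X)$-space to $Z=\mathbb P^s\times\mathbb P^{r+1}$, and let $L$ be a divisor of bidegree $((2s+1)n,\nu)$. For $P\in\cS$, let $X_P^*$ be the part of degree less than $2n$ of the Taylor series of $X_P$ at $P$. Let $I_P$ be the ideal generated by
\[ (x-P)^\alpha\quad(|\alpha|=2n),\qquad\theta_i-\theta_i(P)\quad(1\le i\le r),\qquad X-X_P^*(x). \]
It defines a subscheme supported at $\widehat P$. Since $x-P$, $\theta-\theta(P)$ and $X-X_P^*$ form a coordinate system there, its Samuel multiplicity is $(2n)^s$.

The listed generators and the $\Delta^{(\tau)}$ are sections of $\cO_Z(L)$. Moreover $\Delta^{(\tau)}\in I_P$ for $|\tau|\le2n$ and $P\in\cS$, because by~\eqref{eq:chain} the function $\Delta^{(\tau)}(x,\theta(P),X_P(x))$ vanishes to order at least $2n$ at $P$.

Let $\sigma\colon\widetilde Z\to Z$ be the blow-up of the union of these subschemes, with exceptional divisor $E$. We claim that $(\sigma^*L-E)\cdot\widetilde Y\ge0$ for every irreducible curve $\widetilde Y\subset\widetilde Z$. If $\sigma$ contracts $\widetilde Y$, this holds because $-E$ is relatively ample. Otherwise put $Y=\sigma(\widetilde Y)$. If $Y$ contains no point $\widehat P$, then $\widetilde Y$ misses $E$ and the claim is clear.

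In the remaining cases there is a section of $\cO_Z(L)$ which does not vanish identically on $Y$ and lies in $I_P$ whenever $\widehat P\in Y$. If $Y$ contains exactly one $\widehat P$, one of the generators of $I_P$ will do. If it contains more than one, Lemma~\ref{lem:curve} provides a suitable $\Delta^{(\tau)}$. Such a section induces a non-zero section of $\cO(\sigma^*L-E)$ on $\widetilde Y$, and the claim follows.

Since $\sigma^*L$ is trivial on $E$, the two facts recalled above give
\[ 0\le(\sigma^*L-E)^{s+r+1}=\binom{s+r+1}{s}\bigl((2s+1)n\bigr)^s\nu^{r+1}-(2n)^s\,\#\cS.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\cP\subset\cP_0$ be non-empty. Take $n$ large, let $\mathcal K$ be as in Proposition~\ref{prop:aux}, and let $\cS$ be the set of $P\in\cP$ such that $\Delta_P\ne0$ for some $\Delta\in\mathcal K$. A vector space over $\Q$ is not a finite union of proper subspaces, so one $\Delta$ serves for all $P\in\cS$. Proposition~\ref{prop:zero} with $\nu=3rk\ge\mu+k$ gives
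\[ \#\cS\le2^{s+r+1}(s+1)^s(3rk)^{r+1}. \]
On the other hand, the surjective restriction map $\cF_\mu(\cP)\otimes\cM_n\to\cF_\mu(\cP\setminus\cS)\otimes\cM_n$ kills $\mathcal K$. Hence
\[ \dim\cF_\mu(\cP\setminus\cS)<\tfrac12\dim\cF_\mu(\cP). \]

Start with $\cP=\cP_0$ and repeatedly replace $\cP$ by $\cP\setminus\cS$. Initially the dimension is at most $\binom{\mu+r}{r}\le2^{\mu+r}$. After at most $\mu+r\le3rk$ steps it is zero, which means that no point is left. Since $s\le r$,
\[ \#\cP_0\le2^{s+r+1}(s+1)^s(3rk)^{r+2}\le(24r^2k)^{r+2}. \]
The theorem now follows from~\eqref{eq:param} and $24\cdot19800<C$.
\end{proof}

\section{Irrationality, Kluyver, Gregory and Wieferich}\label{sec:more}

Besides the analogues of $\gamma$, Kaneko, Matsusaka and Seki studied $G_\A(m)\coloneqq(G_{p-m}\bmod p)_p$ for $m\ge2$. They proved in~\cite[Theorem~3.2]{KMS} that
\begin{equation}\label{eq:gregory}
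G_\A(m)=-\sum_{j=1}^m(-1)^{m-j}\binom mj\la(j+1),
\end{equation}
and deduced $G_\A(m)\neq0$ from the ABC-conjecture. Under the same conjecture $G_\A(m)$ is irrational~\cite[Corollary~8.3]{MS}. For almost all $m$ the hypothesis can now be dropped.

\begin{theorem}\label{thm:gregory}
Let $V\subset\A$ be a subspace of dimension at most $d$. For $M\ge3$,
\[ \#\{2\le m\le M:G_\A(m)\in V\}\ll_d\frac{M\log\log M}{\log M}. \]
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:almostall} and~\ref{thm:gregory}]
For the former, put $z_m=\gaK{m}-\gaW+1$ and $\kappa=1$, and enlarge $V$ by $1$ and $\gaW$. For the latter, put $z_m=-G_\A(m)$ and $\kappa=0$. By Proposition~\ref{prop:KMS} and~\eqref{eq:gregory},
\[ z_m=\sum_{j=1}^m\epsilon_{m,j}\,\la(j+1),\qquad\epsilon_{m,j}=\frac{(-1)^{m-j}}{(m-j)^\kappa}\binom mj\quad(j<m), \]
with some $\epsilon_{m,m}\in\Q$. By summing over geometrically decreasing intervals, it suffices to prove the bound for the set $T$ of $m\in(3M/4,M]$ with $z_m\in V$, where $M$ is large in terms of $d$.

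Consider the linear map $\Q^{\pi(M+1)}\to\A$ sending the basis vector indexed by $l$ to $\log_\A(l)$. Let $U$ be the inverse image of $V$ and put $t=\dim U+1$. Theorem~\ref{thm:main} shows that
\[ t\ll_d\frac{M\log\log M}{(\log M)^2}. \]
The interval $((M+1)/2,3M/4]$ contains $\gg M/\log M$ primes. Cutting them into blocks of $t$ consecutive primes, we find primes $l_1<\cdots<l_t$ in this interval with $l_t-l_1\ll t\log M$. Put $j_i=l_i-1$.

For $m\in T$, factoring each $j+1$ lifts $z_m$ to a vector of $U$. Since $2l_i>M+1$ and $j_i<m$, the $l_i$-coordinate of this vector is $l_i\epsilon_{m,j_i}$. The projection of $U$ to these $t$ coordinates is not surjective. So there are rational numbers $\eta_1,\dots,\eta_t$, not all zero, such that
\[ \sum_{i=1}^t\frac{\eta_i}{(m-j_i)^\kappa}\binom{m}{j_i}=0\qquad(m\in T). \]

As a rational function of $m$, the left-hand side is not zero. For $\kappa=0$ the binomial coefficients have distinct degrees, and for $\kappa=1$ the residue at $m=j_i$ is $\eta_i$. Dividing by $\binom m{j_1}$ and multiplying by $\prod_i(m-j_i)^\kappa$, we obtain a non-zero polynomial of degree at most $l_t-l_1+t$ which vanishes on $T$. Thus $\#T\ll t\log M$, as required.
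\end{proof}

In the one-parameter family of~\cite{MMY} the exceptions are far fewer. Define the Gregory polynomials by $t(1+t)^x/\log(1+t)=\sum_{n\ge0}G_n(x)t^n$ and, for $x\in\Q$, put
\[ \gaM(x)\coloneqq\left(\sum_{n=1}^{p-2}\frac{(-1)^{n-1}G_n(x)}{n}\bmod p\right)_p. \]
It is shown in~\cite[\S3.2]{MMY} that, for $x\ne-1,-2$,
\begin{equation}\label{eq:MMY}
\gaM(x)=\gaW+\la(x+2)-\la(x+1)-1.
\end{equation}

\begin{theorem}
Let $N\ge3$. Among the rational numbers $x$ with numerator and denominator at most $N$ in absolute value, only $O((\log N)^5)$ have $\gaM(x)\in\Q$.
\end{theorem}

\begin{proof}
Let $x\ne-1,-2$. The numbers $x+2$, $-x-1$, $-1$ are non-zero and have sum zero. In some order they are therefore $cP_0$, $cP_1$, $-c$, with $c\in\Q^\times$, $P\in\Sigma_1$ and $\den(P)\le3N$. Each $P$ arises from at most six values of $x$. Applying the odd function $\la$ to the three numbers and adding gives
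\[ \la(x+2)-\la(x+1)=cS_\A(P). \]
If $\gaM(x)\in\Q$, then $S_\A(P)\in\Q+\Q\gaW$ by~\eqref{eq:MMY}. Now use Theorem~\ref{thm:count} with $s=1$, $d=2$ and $h=\log(3N)$.
\end{proof}

Finally we record what the method gives for $\log_\A$ itself. With $V=0$, the next theorem bounds the number of bases that have only finitely many non-Wieferich primes.

\begin{theorem}
Let $V\subset\A$ be a subspace of dimension at most $d$. For $N\ge3$,
\begin{align*}
\#\{1\le a\le N:\log_\A(a)\in V\}&\le\exp\Bigl(O_d\bigl(\sqrt{\log N\log\log N}\bigr)\Bigr),\\
\#\{l\le N:l\text{ prime},\ \log_\A(l)\in V\}&\ll_d\log N\log\log N.
\end{align*}
\end{theorem}

\begin{proof}
We may assume that $N$ is large. The first bound is Corollary~\ref{cor:integers} with $h=\log N$ and $s=\lceil\sqrt{h/\log h}\rceil$.

For the second, let $t$ be the number of primes in question, and assume $t\ge7$. Apply the corollary to their $2^t$ square-free products, with $h=t\log N$ and $s=\lceil6\log N\rceil$. This gives
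\[ t\log2\le\frac t3+O_d(\log N\log t), \]
so $t/\log t\ll_d\log N$, and the bound follows.
\end{proof}

\begin{remark}
The lower bound~\eqref{eq:lower} does not need all primes. Let $\mathcal T$ be a set of primes with
\[ \limsup_{z\to\infty}\frac{1}{\log z}\sum_{p\le z,\ p\in\mathcal T}\frac{\log p}{p}=\delta>0. \]
For infinitely many $n$, the primes of $\mathcal T$ in the range~\eqref{eq:range} contribute at least $\delta s/2$ to $\sum(\log p)/p$. Proposition~\ref{prop:aux} holds for these $n$ once $300$ is replaced by a constant depending on $\delta$. Hence our theorems remain true, with constants depending on $\delta$, for the images in $\prod_{p\in\mathcal T}\Z/p\Z\big/\bigoplus_{p\in\mathcal T}\Z/p\Z$.
\end{remark}

\begin{remark}
One expects that $1$, $\gaW$ and all the $\log_\A(l)$ are linearly independent, or equivalently that $\dim\cE_M=\pi(M+1)+2$ for every $M$. We have not proved this. Theorem~\ref{thm:main} does show that the $\log_\A(l)$ become linearly independent after a set of primes of relative density zero is discarded, namely those $l$ with $\log_\A(l)\in\cL_{l-1}$. Our counting argument, however, cannot detect a single relation. In particular it does not decide whether $\gaW\neq0$, that is, whether there are infinitely many non-Wilson primes.
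\end{remark}

\end{document}
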